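# The sharp Hardy–Sobolev–Maz'ya inequality on convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tertikas and Tintarev conjectured that the best constant in the Hardy–Sobolev–Maz'ya inequality is the same for every convex domain in $\mathbb R^n$ as for the half-space. We prove the conjecture for $n=3$: on every convex domain, the sharp Hardy term and the sharp Sobolev term can be subtracted from the Dirichlet integral simultaneously. This follows from a majorization principle with a Möbius covariant weight, valid on every non-dense open subset of $\mathbb R^3$. The principle also gives sharp trace remainders. We then show that the conjecture is false for every $n\ge 6$, where a slab is a counterexample.

## 1. Introduction

### 1.1. The problem

Sharp Hardy inequalities have no extremals, so one asks what can be added to them, and with which constant. Alvino, Ferone and Volpicelli [AFV] found the sharp trace remainder for the Hardy inequality with a point singularity in a half-space. For the Hardy inequality with the distance to the boundary of a convex domain, the study of remainders goes back to Brezis and Marcus [BM]. In that setting the natural scale-invariant remainder is the critical Sobolev norm, and its sharp constant has remained unknown.

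All functions below are real valued. Let $n\ge3$ and $q=\frac{2n}{n-2}$. For a nonempty open set $\Omega\subsetneq\mathbb R^n$, let $d(x)=\operatorname{dist}(x,\partial\Omega)$, and let $\operatorname{Lip}_c(\Omega)$ denote the Lipschitz functions with compact support in $\Omega$. For $V\in L^\infty_{\rm loc}(\Omega)$ put

$$
E_V(u)=\int_\Omega\big(|\nabla u|^2-Vu^2\big)\,dx,\qquad 
C(\Omega,V)=\inf_{0\ne u\in \operatorname{Lip}_c(\Omega)}\frac{E_V(u)}{\|u\|_q^2}.
$$

Write $C(\Omega)=C\big(\Omega,\frac1{4d^2}\big)$ and $C_n=C(\mathbb R^n_+)$. Let $S_n$ be the sharp Sobolev constant [Au, Ta], so that $S_3=3(\pi/2)^{4/3}$. The following results are known.

* Maz'ya [Ma] proved that $C_n>0$.
* For $n\ge4$ one has $C_n<S_n$, and Tertikas and Tintarev [TT] proved that $C_n$ is attained.
* Benguria, Frank and Loss [BFL] proved that $C_3=S_3$ and that $C(\Omega)=C_n$ for balls. They also noted that $C(\Omega)\le C_n$ for all convex $\Omega$.
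* Filippas, Maz'ya and Tertikas [FMT] proved that $C(\Omega)>0$ for bounded convex $C^2$ domains.
* Frank and Loss [FL] proved that $C(\Omega)\ge K_n>0$ for all convex domains, with a non-sharp constant $K_n$.

Higher-order versions of the half-space results are in [LY, LT].

**Conjecture** ([TT]; see also [BFL, §1] and [FL, §1.1]). *$C(\Omega)=C_n$ for every convex domain $\Omega\subsetneq\mathbb R^n$.*

To our knowledge, the ball was the only nontrivial case settled so far.

### 1.2. Results

**Theorem 1.1.** *Let $\Omega\subsetneq\mathbb R^3$ be a convex domain. For all $u\in\operatorname{Lip}_c(\Omega)$,*

$$
\int_\Omega|\nabla u|^2dx\ \ge\ \frac14\int_\Omega\frac{u^2}{d^2}\,dx+3\Big(\frac\pi2\Big)^{4/3}\Big(\int_\Omega u^6dx\Big)^{1/3}.
$$

*The constant $3(\pi/2)^{4/3}$ is optimal and is not attained. In particular, the conjecture holds for $n=3$.*

We prove a stronger statement, which does not need convexity. A *generalized ball* $B\subset\mathbb R^n$ is an open ball, the exterior of a closed ball, or an open half-space. If $\partial B$ is the sphere with centre $a$ and radius $R$, put

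$$
\rho_B(x)=\frac{\big|R^2-|x-a|^2\big|}{2R},\qquad x\in B.
$$

If $B$ is a half-space, put $\rho_B=\operatorname{dist}(\cdot,\partial B)$. In each case $\rho_B^{-2}|dx|^2$ is the hyperbolic metric of $B$. For an open set $\Omega$ that is not dense, define

$$
\rho_\Omega(x)=\inf\{\rho_B(x):\ B\supset\Omega\text{ a generalized ball}\},\qquad x\in\Omega .
$$

Since $\rho_B\ge\frac12\operatorname{dist}(\cdot,\partial B)$, we always have $\rho_\Omega\ge d/2$. Using supporting half-spaces, we see that

$$
\rho_\Omega\le d\qquad\text{if $\Omega$ is convex.}\tag{1.1}
$$

If the complement of $\Omega$ is a union of closed balls of radius $R$, then $\rho_\Omega\le d+d^2/(2R)$.

**Theorem 1.2 (majorization principle).** *Let $\Omega\subset\mathbb R^3$ be nonempty, open and not dense. For every $u\in\operatorname{Lip}_c(\Omega)$ there is $v\in\dot H^1(\mathbb R^3)$ such that*

$$
v\ge|u|\ \text{ a.e. in }\mathbb R^3,\qquad 
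\int_{\mathbb R^3}|\nabla v|^2dx\le\int_\Omega\Big(|\nabla u|^2-\frac{u^2}{4\rho_\Omega^2}\Big)dx .
$$

*Moreover $C\big(\Omega,\frac1{4\rho_\Omega^2}\big)=S_3$. This infimum is not attained, in the sense that no minimizing sequence normalized in $L^6$ converges in $L^6$.*

Benguria, Frank and Loss asked for a conformally covariant version of their inequality on general domains, and proposed the harmonic or the hyperbolic radius as the weight. Theorem 1.2 gives such a version in $\mathbb R^3$, with the radius $\rho_\Omega$ instead.

By Theorem 1.2 and (1.1), any lower bound for the Dirichlet integral on $\mathbb R^3$ that is monotone in $|u|$ survives, with the same constant, when the Hardy term of a convex domain is subtracted. We give some examples. For $2\le\beta<3$ let

$$
H(3,\beta)=2\,\frac{\Gamma(\frac{\beta+1}4)\,\Gamma(\frac{5-\beta}4)}{\Gamma(\frac{\beta-1}4)\,\Gamma(\frac{3-\beta}4)}
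$$

be the constant of [AFV].

**Corollary 1.3.** *Let $\Omega\subsetneq\mathbb R^3$ be a convex domain and let $u\in\operatorname{Lip}_c(\Omega)$.*

*(i) For every $y\in\mathbb R^3$,*

$$
\int_\Omega|\nabla u|^2\ge\frac14\int_\Omega\frac{u^2}{d^2}+\frac14\int_\Omega\frac{u^2}{|x-y|^2}.
$$

*(ii) Suppose that $\Omega$ is symmetric about the plane $\{x_3=0\}$ and contains $0$. Put $\Omega_+=\Omega\cap\{x_3>0\}$ and $\Omega_0=\Omega\cap\{x_3=0\}$. Then*

$$
\int_{\Omega_+}\Big(|\nabla u|^2-\frac{u^2}{4d^2}\Big)\ \ge\ \frac{(\beta-2)^2}4\int_{\Omega_+}\frac{u^2}{|x|^2}+H(3,\beta)\int_{\Omega_0}\frac{u^2}{|x|},
$$

$$
\int_{\Omega_+}\Big(|\nabla u|^2-\frac{u^2}{4d^2}\Big)\ \ge\ \sqrt\pi\,\Big(\int_{\Omega_0}u^4\Big)^{1/2}.
$$

*The constants $H(3,\beta)$ and $\sqrt\pi$ are optimal.*

In high dimensions the half-space is not extremal.

**Theorem 1.4.** *(a) Let $n\ge6$. Then $C\big(\mathbb R^{n-1}\times(0,2)\big)<C_n$. The same strict inequality holds for all sufficiently flat ellipsoids of revolution. Thus the conjecture is false for $n\ge6$.*

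*(b) Let $n\ge4$. If $\Omega$ is obtained from $\mathbb R^n_+$ by removing a sufficiently small closed ball centred at $(0,\dots,0,1)$, then $C\big(\Omega,\frac1{4\rho_\Omega^2}\big)<C_n$.*

So the inequality with weight $1/(4\rho_\Omega^2)$ and the half-space constant holds on all non-dense domains if and only if $n=3$. We do not settle the original conjecture for $n=4$ and $n=5$.

### 1.3. Method

Theorem 1.2 has two ingredients.

In Section 2 we prove a Hardy inequality with respect to the measure $|x-y|^{-2}dx$, for every $y\in\Omega$. As in [AFV], we use the classical method of calibrating vector fields. Our field is discontinuous, and it is assembled from the fields of all the balls in the complement of $\Omega$.

In Section 3 we show that, for an arbitrary potential, these weighted inequalities are equivalent to the sharp Sobolev inequality. The reason is that the square of a Newtonian potential in $\mathbb R^3$ is a positive superposition of Newtonian kernels of $\mathbb R^4$.

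Section 4 combines the two ingredients. Section 5 contains the counterexamples and is independent of the rest.

## 2. A weighted Hardy inequality

**Proposition 2.1.** *Let $K_i=\overline B(a_i,R_i)$, $1\le i\le N$, be closed balls in $\mathbb R^3$, which may overlap. On $D=\mathbb R^3\setminus\bigcup_iK_i$ put*

$$
\lambda_i(x)=\frac{R_i}{|x-a_i|^2-R_i^2},\qquad \lambda=\max_i\lambda_i .
$$

*If $w$ is a bounded Lipschitz function that vanishes near $\bigcup_iK_i$, then*

$$
\int_D|\nabla w|^2dx\ge\int_D\lambda^2w^2dx. \tag{2.1}
$$

It is essential that $w$ is not required to decay at infinity.

*Proof.* On $D$ define

$$
z_i=\frac{R_i}{|x-a_i|}\in(0,1),\qquad \nu_i=\frac{x-a_i}{|x-a_i|},\qquad \zeta_i=z_i\nu_i .
$$

Direct differentiation gives

$$
\nabla z_i=-\frac{z_i^2}{R_i}\nu_i,\qquad 
\nabla\lambda_i=-\frac{2\lambda_i^2}{z_i}\nu_i,\qquad 
\operatorname{div}\zeta_i=\frac{R_i}{|x-a_i|^2}=\lambda_i(1-z_i^2). \tag{2.2}
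$$

The last identity uses that the dimension is three.

For fixed $w$, the right side of (2.1) is continuous under small changes of the centres and radii, and the left side does not change. We may therefore assume that the centres are pairwise distinct and that the radii are pairwise distinct. Each set $\Sigma_{ij}=\{R_i|x-a_j|=R_j|x-a_i|\}$, $i\neq j$, is then a sphere, and $\Sigma_{ij}\cap D=\{z_i=z_j\}$. After a further generic change of the radii, different pairs $\{i,j\}$ give different spheres.

*Step 1: the field.* Put

$$
\Lambda_i(x)=\max\{\lambda_j(x):\ z_j(x)>z_i(x)\},\qquad\max\emptyset=0,
$$

and define

$$
Y=\sum_{i=1}^N(\lambda_i-\Lambda_i)_+\,\zeta_i .
$$

The field $Y$ is locally bounded in $D$ and is $O(|x|^{-3})$ at infinity. On each region where the order of $z_1,\dots,z_N$ is fixed, it is the restriction of a locally Lipschitz field on $D$. We claim that

$$
\operatorname{div}Y+|Y|^2+\lambda^2\le0\qquad\text{in }\mathcal D'(D). \tag{2.3}
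$$

*Step 2: the pointwise inequality.* At almost every point of $D$, the $z_i$ are pairwise distinct and so are the $\lambda_i$. Both orderings are constant near such a point.

Run through the indices in order of decreasing $z_i$. The indices that contribute to $Y$ are those at which $\lambda_i$ exceeds all earlier values. Relabel them $1,\dots,m$ and put $\lambda_0=0$. Near the point we then have

$$
z_1>\dots>z_m,\qquad \lambda_1<\dots<\lambda_m=\lambda,\qquad 
Y=\sum_{j=1}^m\delta_j\zeta_j,
$$

where $\delta_j=\lambda_j-\lambda_{j-1}>0$ and $\sum_j\delta_j=\lambda$. By (2.2),

$$
\operatorname{div}Y=\sum_{j=1}^m\delta_j\lambda_j(1-z_j^2)-2\sum_{j=1}^m\lambda_j^2+2\sum_{j=2}^m\lambda_{j-1}^2\,\frac{z_j}{z_{j-1}}\,\nu_j\cdot\nu_{j-1}.
$$

Since $z_j<z_{j-1}$, the last two terms together are at most $-2\lambda^2$. In the first sum we use $\lambda_j\le\lambda$. This gives

$$
\operatorname{div}Y\le\lambda\sum_j\delta_j(1-z_j^2)-2\lambda^2=-\lambda^2-\lambda\sum_j\delta_jz_j^2 .
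$$

By the Cauchy–Schwarz inequality, $|Y|^2\le\big(\sum_j\delta_jz_j\big)^2\le\lambda\sum_j\delta_jz_j^2$. Hence the inequality in (2.3) holds almost everywhere.

*Step 3: the jumps.* Let $Z$ be the union of the pairwise intersections of the spheres $\Sigma_{ij}$. It is a finite union of circles and points.

Consider a point of $(\Sigma_{ij}\cap D)\setminus Z$. Near it, the indices $i$ and $j$ are adjacent in the ordering of the $z_k$, and their exchange is the only change in that ordering. Thus all other terms of $Y$ are Lipschitz there. Let $M$ be the maximum of $\lambda_k$ over the indices that precede both $i$ and $j$, with $M=0$ if there are none. Put $\alpha=(\lambda_i-M)_+$ and $\gamma=(\lambda_j-M)_+$. The terms with indices $i$ and $j$ add up to

$$
\begin{aligned}
\alpha\zeta_i+(\gamma-\alpha)_+\zeta_j&\qquad\text{where }z_i>z_j,\\
(\alpha-\gamma)_+\zeta_i+\gamma\zeta_j&\qquad\text{where }z_i<z_j .
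\end{aligned}
$$

The first expression minus the second is $\min(\alpha,\gamma)(\zeta_i-\zeta_j)$.

On $\Sigma_{ij}$ write $z=z_i=z_j$. The vector

$$
\mathbf n=\nabla(z_i-z_j)=-z^2\Big(\frac{\nu_i}{R_i}-\frac{\nu_j}{R_j}\Big)\neq0
$$

is normal to $\Sigma_{ij}$ and points into $\{z_i>z_j\}$. The singular part of $\operatorname{div}Y$ therefore has surface density

$$
\min(\alpha,\gamma)\,(\zeta_i-\zeta_j)\cdot\frac{\mathbf n}{|\mathbf n|}
=-\frac{\min(\alpha,\gamma)\,z^3}{|\mathbf n|}\Big(\frac1{R_i}+\frac1{R_j}\Big)(1-\nu_i\cdot\nu_j)\le0 .
$$

This proves (2.3) in $D\setminus Z$. There are cutoff functions $\eta_\varepsilon$ that vanish near $Z$, equal $1$ outside the $\varepsilon$-neighbourhood of $Z$, and satisfy $\|\nabla\eta_\varepsilon\|_{1}=O(\varepsilon)$. Since $Y$ is locally bounded, (2.3) extends to all of $D$.

*Step 4: conclusion.* Let $\chi_L=\chi(\cdot/L)$, where $\chi\in C_c^\infty(\mathbb R^3)$, $0\le\chi\le1$, and $\chi=1$ near $0$. Testing (2.3) with $\chi_Lw^2$ gives

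$$
\int\chi_L(|Y|^2+\lambda^2)w^2\le2\int\chi_Lw\,Y\cdot\nabla w+\int w^2\,Y\cdot\nabla\chi_L .
$$

The last integral is $O(L^{-1})$, and $2wY\cdot\nabla w\le|Y|^2w^2+|\nabla w|^2$. Hence

$$
\int\chi_L\lambda^2w^2\le\int|\nabla w|^2+O(L^{-1}).
$$

Let $L\to\infty$. ∎

**Proposition 2.2.** *Let $\Omega\subset\mathbb R^3$ be open and not dense. For all $y\in\Omega$ and $w\in\operatorname{Lip}_c(\Omega)$,*

$$
\int_\Omega\frac{|\nabla w|^2}{|x-y|^2}\,dx\ \ge\ \frac14\int_\Omega\frac{w^2}{\rho_\Omega^2\,|x-y|^2}\,dx .
$$

*Proof.* We may take $y=0$. For every generalized ball $B$, the function $\rho_B$ is the restriction to $B$ of a polynomial

$$
p(x)=\alpha|x|^2+b\cdot x+\gamma,\qquad |b|^2-4\alpha\gamma=1,
$$

and $B=\{p>0\}$. The coefficient vectors of the generalized balls that contain $\Omega$ form a subset of $\mathbb R^5$, which has a countable dense subset. So $\rho_\Omega$ is the infimum of countably many $\rho_B$. By monotone convergence, it suffices to prove the inequality with $\rho_\Omega$ replaced by $\rho=\min_{i\le N}\rho_{B_i}$, where $B_1,\dots,B_N\supset\Omega$.

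Since $0\in B_i$, the corresponding coefficient $\gamma_i$ is positive. Under the inversion $\xi=x/|x|^2$,

$$
\frac{\rho_{B_i}(x)}{|x|^2}=\alpha_i+b_i\cdot\xi+\gamma_i|\xi|^2=\frac{|\xi-a_i|^2-R_i^2}{2R_i},\qquad R_i=\frac1{2\gamma_i},\quad a_i=-\frac{b_i}{2\gamma_i}.
$$

In the notation of Proposition 2.1, this says that $\lambda(\xi)=|x|^2/(2\rho(x))$.

The function $\tilde w(\xi)=w(x)$, with $\tilde w(0)=0$, vanishes near $0$ and near the balls $\overline B(a_i,R_i)$. It is bounded and Lipschitz. Since $|\nabla\tilde w(\xi)|=|x|^2|\nabla w(x)|$ and $d\xi=|x|^{-6}dx$, inequality (2.1) for $\tilde w$ is the required inequality. ∎

## 3. A criterion for the sharp Sobolev inequality

**Theorem 3.1.** *Let $\Omega\subset\mathbb R^3$ be open and let $V\in L^\infty_{\rm loc}(\Omega)$. The following are equivalent.*

*(a) For all $y\in\Omega$ and $w\in\operatorname{Lip}_c(\Omega)$,*

$$
\int_\Omega\frac{|\nabla w|^2-Vw^2}{|x-y|^2}\,dx\ge0 .
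$$

*(b) For every $u\in\operatorname{Lip}_c(\Omega)$ there is $v\in\dot H^1(\mathbb R^3)$ with $v\ge|u|$ a.e. and $\|\nabla v\|_2^2\le E_V(u)$.*

*(c) $E_V(u)\ge S_3\|u\|_6^2$ for all $u\in\operatorname{Lip}_c(\Omega)$.*

*Proof.* For $w\in\operatorname{Lip}_c(\Omega)$ put $F_w=|\nabla w|^2-Vw^2$. This function is bounded and vanishes outside $K=\operatorname{supp}w$. For smooth $P>0$, integration by parts gives the usual ground state identity

$$
E_V(Pw)=\int P^2F_w\,dx+\int(-\Delta P)Pw^2\,dx. \tag{3.1}
$$

**(a) ⇒ (b).** *Step 1.* Fix $w$ and define on $\mathbb R^4=\mathbb R^3\times\mathbb R$

$$
\Phi(y,s)=\int_{\mathbb R^3}\frac{F_w(x)}{|x-y|^2+s^2}\,dx .
$$

The function $\Phi$ is continuous on $\mathbb R^4$, because $F_w$ is bounded with compact support and $|x|^{-2}\in L^1_{\rm loc}(\mathbb R^3)$. It is harmonic outside $K\times\{0\}$ and tends to $0$ at infinity. By (a), it is nonnegative on $K\times\{0\}$. The minimum principle gives $\Phi\ge0$ on $\mathbb R^4$.

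*Step 2.* We use the elementary formula, a case of Feynman's parametrization,

$$
\frac1{AB}=\frac2\pi\int_0^{\pi/2}\frac{d\theta}{A^2\cos^2\theta+B^2\sin^2\theta},\qquad A,B>0 .
$$

For $y_1,y_2\in\mathbb R^3$ put $y_\theta=y_1\cos^2\theta+y_2\sin^2\theta$ and $s_\theta=|y_1-y_2|\sin\theta\cos\theta$. Then

$$
|x-y_1|^2\cos^2\theta+|x-y_2|^2\sin^2\theta=|x-y_\theta|^2+s_\theta^2 .
$$

Consequently

$$
\int\frac{F_w(x)}{|x-y_1|\,|x-y_2|}\,dx=\frac2\pi\int_0^{\pi/2}\Phi(y_\theta,s_\theta)\,d\theta\ge0. \tag{3.2}
$$

Fubini's theorem applies here and in the next step, since $\sup_y\int|F_w|\,|x-y|^{-2}dx<\infty$.

*Step 3.* For $f\in L^{6/5}(\mathbb R^3)$ let

$$
\|f\|_*=\sup\Big\{\int fv:\ v\in\dot H^1(\mathbb R^3),\ \|\nabla v\|_2\le1\Big\}.
$$

By the Sobolev inequality, this is a continuous norm on $L^{6/5}$.

Let $0\le f\in C_c^\infty(\mathbb R^3)$ with $f\ne0$, and put $P=f*\frac1{4\pi|x|}$. Then $P$ is smooth and positive, $-\Delta P=f$, and $\int fP=\|f\|_*^2$. Integrating (3.2) against $f(y_1)f(y_2)$ gives $\int P^2F_w\ge0$ for every $w\in\operatorname{Lip}_c(\Omega)$.

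Given $u\in\operatorname{Lip}_c(\Omega)$, take $w=u/P$ in (3.1). By the Cauchy–Schwarz inequality,

$$
E_V(u)\ge\int\frac{fu^2}{P}\ge\frac{\big(\int f|u|\big)^2}{\int fP}.
$$

Thus $E_V(u)\ge0$, and by density

$$
\int f|u|\le E_V(u)^{1/2}\,\|f\|_*\qquad\text{for all }0\le f\in L^{6/5}(\mathbb R^3). \tag{3.3}
$$

*Step 4.* Let $\mathcal C$ be the set of all $g\in L^6(\mathbb R^3)$ such that $g\le v$ a.e. for some $v\in\dot H^1$ with $\|\nabla v\|_2^2\le E_V(u)$. This set is convex. It is closed in $L^6$ because closed balls of $\dot H^1$ are weakly compact.

Suppose that $|u|\notin\mathcal C$. By the Hahn–Banach theorem there is $f\in L^{6/5}$ with

$$
\int f|u|>\sup_{g\in\mathcal C}\int fg .
$$

Since $\mathcal C$ contains every nonpositive function in $L^6$, we have $f\ge0$. The supremum is at least $E_V(u)^{1/2}\|f\|_*$, which contradicts (3.3). Hence $|u|\in\mathcal C$, which is (b).

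**(b) ⇒ (c).** Apply the Sobolev inequality to $v$.

**(c) ⇒ (a).** Let $P_\varepsilon=(\varepsilon^2+|x-y|^2)^{-1/2}$. Then $-\Delta P_\varepsilon=3\varepsilon^2P_\varepsilon^5$ and $\|3\varepsilon^2P_\varepsilon^4\|_{3/2}=S_3$. By (c), (3.1) and Hölder's inequality,

$$
S_3\|P_\varepsilon w\|_6^2\le E_V(P_\varepsilon w)\le\int P_\varepsilon^2F_w+S_3\|P_\varepsilon w\|_6^2 .
$$

So $\int P_\varepsilon^2F_w\ge0$. Let $\varepsilon\to0$. ∎

**Remark.** Suppose that $\Omega$ is bounded and smooth, $V\in C^1(\overline\Omega)$, and $-\Delta-V$ is coercive. Normalize its Green function so that $G(x,y)=|x-y|^{-1}-\phi(y)+o(1)$ as $x\to y$. With $h=|x-y|\,G(x,y)$, integration by parts gives

$$
\int_\Omega\frac{F_w}{|x-y|^2}\,dx=\int_\Omega G(x,y)^2\,\big|\nabla(w/h)\big|^2dx+4\pi\phi(y)\,w(y)^2 .
$$

So $\phi\ge0$ implies (a), and hence (c). That $\phi\ge0$ implies (c) was conjectured by Brezis [Br] and proved by Druet [Dr] using blow-up analysis; see also [Esp]. Theorem 3.1 was motivated by that result. It gives an elementary proof of it, and it needs no compactness, no coercivity and no bound on $V$ near the boundary.

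## 4. Proofs of the three-dimensional results

**Proof of Theorem 1.2.** The potential $V=1/(4\rho_\Omega^2)$ is at most $d^{-2}$, so it is locally bounded. By Proposition 2.2 it satisfies condition (a) of Theorem 3.1. Hence (b) and (c) hold.

Since $V\ge0$, and the Sobolev constant of every nonempty open set is $S_3$, we also have $C(\Omega,V)\le S_3$.

Finally, suppose that $\|u_k\|_6=1$, $E_V(u_k)\to S_3$ and $u_k\to u$ in $L^6$. Let $v_k\ge|u_k|$ be the majorants from (b). A subsequence converges weakly in $\dot H^1$ to some $v\ge|u|$ with $\|\nabla v\|_2^2\le S_3$. Then $\|v\|_6\le1=\|u\|_6$, so $v=|u|$ and $v$ is a Sobolev extremal. Such extremals vanish nowhere. But $u=0$ on the complement of $\Omega$, which has positive measure. This is a contradiction. ∎

**Proof of Theorem 1.1.** The inequality follows from Theorem 1.2 and (1.1). Optimality and non-attainment follow exactly as above. ∎

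**Proof of Corollary 1.3.** For (i), apply the classical inequality $\int|\nabla v|^2\ge\frac14\int v^2|x-y|^{-2}$ to the majorant $v$ of $u$.

For (ii), we use the sharp inequalities of [AFV, Theorem 1.1] and [Es]. For $v\in\dot H^1(\mathbb R^3)$ they state that

$$
\int_{\mathbb R^3_+}|\nabla v|^2\ge\frac{(\beta-2)^2}4\int_{\mathbb R^3_+}\frac{v^2}{|x|^2}+H(3,\beta)\int_{\partial\mathbb R^3_+}\frac{v^2}{|x|},
\qquad
\int_{\mathbb R^3_+}|\nabla v|^2\ge\sqrt\pi\,\|v\|_{L^4(\partial\mathbb R^3_+)}^2 .
$$

Replacing $u$ by $u(x_1,x_2,|x_3|)$, we may assume that $u$ is even in $x_3$. Let $v$ be its majorant. The inequality $v\ge|u|$ passes to the traces on $\{x_3=0\}$. Apply the displayed inequalities to $v$ in both half-spaces, add, and divide by two.

A larger constant in (ii) would improve one of the displayed inequalities for all functions supported near $0$. By scaling and density it would then improve it for all functions, which is impossible. ∎

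**Remark.** Frank and Loss [FL, §3] showed that, on a convex domain in $\mathbb R^3$, the Hardy–Sobolev–Maz'ya inequality with constant $K$ implies a Cwikel–Lieb–Rozenblum bound with constant $e^{1/2}K^{-3/2}$. Theorem 1.1 therefore shows that $-\Delta-\frac1{4d^2}+W$ has at most

$$
\frac{4\sqrt e}{3\sqrt3\,\pi^2}\int_\Omega W_-^{3/2}\,dx
$$

negative eigenvalues. This constant is within a factor $\sqrt e$ of the best possible one.

## 5. Counterexamples

In this section $n\ge4$. Write $x=(x',t)\in\mathbb R^{n-1}\times(0,\infty)$ and $V_0=1/(4t^2)$. The half-space form is

$$
E_0(u)=\int_{\mathbb R^n_+}\big(|\nabla u|^2-V_0u^2\big)=\int_{\mathbb R^n_+}t\,\big|\nabla(t^{-1/2}u)\big|^2,\qquad u\in\operatorname{Lip}_c(\mathbb R^n_+). \tag{5.1}
$$

Let $\mathcal H\subset L^q$ be the completion of $C_c^\infty(\mathbb R^n_+)$ in the norm $E_0^{1/2}$. We use two published facts.

* The constant $C_n$ is attained by a positive function $U\in\mathcal H$ with $\|U\|_q=1$ [TT]. It is smooth in $\mathbb R^n_+$ and satisfies $E_0(U,\varphi)=C_n\int U^{q-1}\varphi$ for all $\varphi\in\mathcal H$.
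* The function $t^{(n-2)/2}U$ is radial about some point in the hyperbolic metric $t^{-2}|dx|^2$ [MS, §2].

We call such a function $U$ a *normalized extremal*. No formula for it is known, and none is needed.

### 5.1. Two lemmas

**Lemma 5.1.** *Let $U$ be a normalized extremal, let $\Omega\subset\mathbb R^n_+$ be open, and let $V\in L^\infty_{\rm loc}(\Omega)$. Let $f$ be a bounded Lipschitz function on $\mathbb R^n_+$ whose support, relative to $\mathbb R^n_+$, lies in $\Omega$. Assume that $(V-V_0)f^2$ is bounded, and that $U^2|\nabla f|^2$ and $U^2(V-V_0)f^2$ are integrable. If*

$$
Q(f):=\int_\Omega U^2\big(|\nabla f|^2-(V-V_0)f^2\big)\,dx<0,
$$

*then $C(\Omega,V)<C_n$.*

*Proof.* Let $\chi_L=\chi(\cdot/L)$ be a standard cutoff equal to $1$ on $\{|x|\le L\}$. By Hölder's inequality,

$$
\int U^2|\nabla\chi_L|^2\le\|\nabla\chi\|_n^2\,\|U\|^2_{L^q(\{|x|>L\})}\to0 .
$$

Hence $Q(\chi_Lf)\to Q(f)$, and we may assume that $f$ has bounded support.

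Take $U_k\in C_c^\infty(\mathbb R^n_+)$ with $U_k\to U$ in $\mathcal H$. Then $U_k\to U$ in $L^q$, and hence in $L^2$ on bounded sets. We have $fU_k\in\operatorname{Lip}_c(\Omega)$ and

$$
E_V(fU_k)=E_0(U_k,f^2U_k)+\int U_k^2\big(|\nabla f|^2-(V-V_0)f^2\big).
$$

The last integral tends to $Q(f)$. By (5.1),

$$
E_0(f^2U_k)^{1/2}\le\|f\|_\infty^2E_0(U_k)^{1/2}+\|U_k\nabla(f^2)\|_2,
$$

so $f^2U_k$ is bounded in $\mathcal H$. Therefore

$$
E_0(U_k,f^2U_k)=E_0(U,f^2U_k)+o(1)\to C_n\int U^qf^2 .
$$

Hölder's inequality and $\|U\|_q=1$ give $\int U^qf^2\le\|fU\|_q^2$. Thus

$$
\lim_{k\to\infty}\big(E_V(fU_k)-C_n\|fU_k\|_q^2\big)\le Q(f)<0 .\qquad∎
$$

**Lemma 5.2.** *There are normalized extremals $U_\varepsilon$ and numbers $c_\varepsilon>0$ such that*

$$
c_\varepsilon^{-1}U_\varepsilon\to t^{1/2}|x|^{1-n}\qquad\text{in }L^2\big(\mathbb R^{n-1}\times(1,2)\big)\quad\text{as }\varepsilon\to0 .
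$$

*Proof.* Horizontal translations and dilations of a normalized extremal give normalized extremals

$$
U_\varepsilon(x)=t^{-(n-2)/2}\,\psi(r_\varepsilon(x)),\qquad\cosh r_\varepsilon=\frac{\varepsilon^2+|x|^2}{2\varepsilon t}.
$$

Here $r_\varepsilon$ is the hyperbolic distance to $(0,\varepsilon)$. The profile $\psi>0$ does not depend on $\varepsilon$, and it satisfies

$$
\psi''+(n-1)\coth r\,\psi'+\tfrac{(n-1)^2}4\psi+C_n\psi^{q-1}=0,\qquad\psi'(0)=0 .
$$

Since $(\sinh^{n-1}r\,\psi')'<0$, the function $\psi$ is decreasing. Together with $\int_0^\infty\psi^q\sinh^{n-1}r\,dr<\infty$, this shows that $\psi$ decays exponentially.

The function $\varphi=(\sinh r)^{(n-1)/2}\psi$ solves

$$
\varphi''=\Big(\frac{(n-1)(n-3)}{4\sinh^2r}-C_n\psi^{q-2}\Big)\varphi .
$$

The coefficient decays exponentially, so this linear equation has a fundamental system asymptotic to $1$ and $r$. Hence

$$
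\psi(r)=A\,r^ke^{-(n-1)r/2}(1+o(1))\qquad\text{as }r\to\infty,
$$

for some $A>0$ and $k\in\{0,1\}$.

As $\varepsilon\to0$ we have $e^{r_\varepsilon}=\frac{|x|^2}{\varepsilon t}(1+o(1))$, uniformly on $\{1\le t\le2\}$. Put $c_\varepsilon=A\,\varepsilon^{(n-1)/2}(\log\frac1\varepsilon)^k$. On that set, $c_\varepsilon^{-1}U_\varepsilon$ converges pointwise to $t^{1/2}|x|^{1-n}$. For small $\varepsilon$ it is bounded there by a fixed multiple of $|x|^{1-n}(1+\log|x|)$. Dominated convergence completes the proof. ∎

### 5.2. Proof of Theorem 1.4(a)

Let $\Omega=\mathbb R^{n-1}\times(0,2)$ and $V=1/(4d^2)$. Then $V=V_0$ for $t\le1$, and $d=2-t$ for $t\ge1$.

Let $f=f(t)$ be Lipschitz, constant on $(0,1]$, and zero on a neighbourhood of $[2,\infty)$. By Lemma 5.2, $f$ satisfies the integrability assumptions of Lemma 5.1 for $U=U_\varepsilon$ with $\varepsilon$ small. By scaling,

$$
\int_{\mathbb R^{n-1}}t\,|x|^{2-2n}dx'=\kappa_n\,t^{2-n}\qquad\text{for some }\kappa_n>0 .
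$$

Lemma 5.2 then gives $c_\varepsilon^{-2}Q(f)\to\kappa_nJ(f)$, where

$$
J(f)=\int_1^2t^{-m}\Big(f'^2-\frac{f^2}{4(2-t)^2}+\frac{f^2}{4t^2}\Big)dt,\qquad m=n-2\ge4 .
$$

By Lemma 5.1, it is enough to find such an $f$ with $J(f)<0$.

On $[1,2]$ write $f=\sqrt{2-t}\;G$. Expanding the square gives

$$
J(f)=\int_1^2t^{-m}\Big((2-t)G'^2-GG'+\frac{(2-t)G^2}{4t^2}\Big)dt .
$$

Choose $G=g\eta_j$, where

$$
g(t)=3+t^2,\qquad \eta_j(t)=\min\Big\{1,\ \frac{\log_+\big(j^2(2-t)\big)}{\log j}\Big\},\qquad j\ge2 .
$$

Call the resulting function $f_j$. It is extended by $4$ for $t\le1$ and by $0$ for $t\ge2$.

We have $\int_1^2(2-t)\eta_j'^2\,dt=1/\log j\to0$. Also

$$
-GG'=-\eta_j^2gg'-\tfrac12g^2(\eta_j^2)',
$$

and $-(\eta_j^2)'dt$ is a probability measure that concentrates at $t=2$. Since $g(2)=7$, it follows that

$$
\lim_{j\to\infty}2^mJ(f_j)=I_m:=\frac{49}2+\int_1^2\Big(\frac2t\Big)^mb(t)\,dt,
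$$

where

$$
\begin{aligned}
b(t)&=(2-t)g'^2-gg'+\frac{(2-t)g^2}{4t^2}\\
&=-\frac{25}4t^3+\frac{17}2t^2-\frac{15}2t+3-\frac9{4t}+\frac9{2t^2}\\
&=(t-1)\Big[\frac94(2-t)(t-1)\Big(1+\frac1t\Big)^2-4(3+t^2)\Big].
\end{aligned}
$$

On $[1,2]$ the square bracket is at most $\frac94-16<0$. So $b\le0$ there, and $I_m$ is decreasing in $m$. For $m=4$, termwise integration gives

$$
\frac{I_4}{16}=\frac{49}{32}-\frac{25}4\log2+\frac{17}4-\frac{45}{16}+\frac78-\frac{135}{256}+\frac{279}{320}
=\frac{5361}{1280}-\frac{25}4\log2 .
$$

This is negative, because $\frac{5361}{1280}<4.19$ and $\frac{25}4\log2>4.33$. Hence $J(f_j)<0$ for every $m\ge4$ and all large $j$. This proves $C(\Omega)<C_n$ for $n\ge6$.

Now fix $u\in\operatorname{Lip}_c(\Omega)$ with $E_V(u)<C_n\|u\|_q^2$. For large $L$, the ellipsoid

$$
\Omega_L=\{L^{-2}|x'|^2+(t-1)^2<1\}\subset\Omega
$$

contains $\operatorname{supp}u$. Its distance function is no larger than that of $\Omega$. The same $u$ therefore shows that $C(\Omega_L)<C_n$. ∎

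### 5.3. Proof of Theorem 1.4(b)

Fix a normalized extremal $U$. Put $e=(0,\dots,0,1)$ and $s=|x-e|$. For small $R>0$ let $\Omega=\mathbb R^n_+\setminus\overline B(e,R)$ and

$$
\lambda=\frac R{s^2-R^2},\qquad V=\max\{V_0,\lambda^2\}\le\frac1{4\rho_\Omega^2},\qquad f=\min\{1,(s/R-2)_+\}.
$$

We have $0\le(V-V_0)f^2\le\lambda^2\,\mathbf 1_{\{s\ge2R\}}\in L^\infty\cap L^{n/2}$. So the integrability assumptions of Lemma 5.1 hold.

On $\{s\le\frac12\}$ the function $U$ lies between two positive constants, and $V_0\le1$. On the annulus $3R<s<\frac12\sqrt R$ we have $f=1$ and $\lambda\ge R/s^2\ge4$, so $V-V_0\ge R^2/(2s^4)$. Hence there are $c,c'>0$, independent of $R$, such that

$$
Q(f)\le R^{n-2}\Big(c-c'\int_3^{1/(2\sqrt R)}\tau^{n-5}\,d\tau\Big).
$$

For $n\ge4$ the integral diverges as $R\to0$. So $Q(f)<0$ for small $R$, and Lemma 5.1 gives

$$
C\Big(\Omega,\frac1{4\rho_\Omega^2}\Big)\le C(\Omega,V)<C_n .\qquad∎
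$$
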